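\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bits}{\{0,1\}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\rank}{\operatorname{rank}}

\title{A Hadamard in every haystack:\\ Explicit sign matrices whose submatrices\\ all have nearly full rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With high probability, every $K\times K$ submatrix of a random $N\times N$ sign matrix has real rank $\Omega(K/\log N)$.
Explicit Ramsey graphs rule out large submatrices of rank one, and explicit two-source extractors guarantee somewhat more, but to our knowledge, no explicit sign matrix was known to guarantee rank $K^{1-o(1)}$, even for $K=\sqrt N$.
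In this paper, we construct, in deterministic time $N^{2+o(1)}$, a sign matrix in which every $K\times K$ submatrix has rank at least $K/2^{(\log\log N)^{O(1)}}$, simultaneously for all $K$.
In fact, every submatrix has the largest possible trace norm up to a factor of the same form.
It follows that on every submatrix, the deterministic, randomized, and entanglement-assisted quantum communication complexities are all within an additive $(\log\log N)^{O(1)}$ of the trivial upper bounds.
Our main tool is an explicit labeling of the entries of a matrix such that every large submatrix contains a dense submatrix that almost entirely carries any label we choose.
\end{abstract}

\section{Introduction}

Matrices without degenerate submatrices appear throughout coding theory and computational complexity.
If the entries may be arbitrary real numbers, then examples are easy to write down, since every square submatrix of a Cauchy matrix is nonsingular.
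If the entries must be $\pm1$, then some degeneracy is forced: by a standard Ramsey argument, every $N\times N$ sign matrix has a constant square submatrix of order $\Omega(\log N)$.
For a random sign matrix, this is essentially the only loss.
Indeed, a random $K\times K$ sign matrix has rank at most $K/2$ with probability at most $2^{K-K^2/4}$, and so a union bound shows that all square submatrices of order $K\geq C\log N$ have rank greater than $K/2$.
It is much harder to exhibit a specific matrix with this behavior.

Chor and Goldreich~\cite{CG} studied this phenomenon in the language of communication complexity.
They showed that a random function remains hard when its inputs are restricted to arbitrary large sets, and that the inner product function remains hard when these sets are considerably larger than $\sqrt N$.
In matrix terms, a $K\times K$ submatrix of the Walsh--Hadamard matrix has spectral norm at most $\sqrt N$, and hence rank at least $K^2/N$.
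This is nearly $K$ only when $K=N^{1-o(1)}$, and the matrix has constant submatrices of order about $\sqrt N$.

Excluding constant submatrices is the problem of constructing bipartite Ramsey graphs.
After a long line of work~\cite{BKSSW,BRSW,Cohen,CZ}, there are now explicit matrices with no constant submatrix of order $(\log N)^{O(1)}$~\cite{Li23}.
By itself, this property says little about the rank of a large submatrix.

A better guarantee comes from two-source extractors, that is, matrices in which every large submatrix has a small average entry.
By Grothendieck's inequality, averages of size $\epsilon$ force the rank to be $\Omega(\epsilon^{-2})$; see~\cite{LS}.
Bourgain~\cite{Bourgain} obtained $\epsilon=N^{-\Omega(1)}$ for submatrices of order slightly less than $\sqrt N$, and Lewko~\cite{Lewko} improved the exponent.
Very recently, Li~\cite{Li26} treated order $N^\delta$ for every fixed $\delta>0$, and~\cite{LowError} treated certain orders $N^{o(1)}$ with a weaker error.
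For $K=N^\delta$, such results give rank $K^{c}$ for some $c=c(\delta)>0$.
For $K$ as small as $2^{(\log\log N)^{O(1)}}$, the extractor of Chattopadhyay and Zuckerman~\cite{CZ} gives rank $2^{(\log K)^{\Omega(1)}}$.
To reach rank $K^{1-o(1)}$ along this route, one would need square-root cancellation in every submatrix, and we know of no explicit matrix for which this has been established.

In this paper, we obtain nearly full rank without proving such cancellation.
The point is that rank cannot increase when we pass to a submatrix.
Thus, it is enough for every submatrix to \textit{contain} a large piece that resembles a Hadamard matrix, regardless of what the remaining entries look like.

\subsection{Our approach}

Throughout, logarithms are taken in base $2$, rank is taken over $\mathbb R$, and $M_{I\times J}$ denotes the submatrix of $M$ with rows in $I$ and columns in $J$.
We write $\|\cdot\|_{2\to2}$, $\|\cdot\|_F$, and $\|\cdot\|_*$ for the spectral, Frobenius, and trace norms.
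We consider the following explicit, worst-case form of the phenomenon in~\cite{CG}:

\begin{problem}
\label{prob.main}
Construct $M\in\{\pm1\}^{N\times N}$ in deterministic time $N^{O(1)}$ so that every $K\times K$ submatrix has rank, and communication complexity, nearly as large as its size allows.
\end{problem}

Every $B\in[-1,1]^{K\times K}$ satisfies
\begin{equation}
\label{eq.trace vs rank}
\|B\|_*
\leq\sqrt{\rank B}\cdot\|B\|_F
\leq\sqrt{\rank B}\cdot K
\leq K^{3/2}.
\end{equation}
Our main result says that this chain of inequalities is nearly tight on every submatrix, even after a substantial perturbation of the entries.

\begin{theorem}
\label{thm.main}
There are an absolute constant $C$ and a deterministic algorithm that, given $N\geq16$, outputs $M\in\{\pm1\}^{N\times N}$ in time $N^{2+o(1)}$ with the following property.
Put
\[
Q:=2^{(\log\log N)^C}.
\]
For all $K\geq1$, all $I,J\subseteq[N]$ of size $K$, and all $B\in[-1,1]^{I\times J}$ such that $M_{xy}B_{xy}\geq\frac13$ for every $(x,y)\in I\times J$, it holds that
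\[
\|B\|_*\geq\frac{K^{3/2}}{Q},
\qquad
\rank B\geq\frac{K}{Q^2}.
\]
In particular, $\rank M_{I\times J}\geq K/Q^2$.
\end{theorem}

This solves Problem~\ref{prob.main} up to a factor that is quasi-polynomial in $\log N$, whereas a factor of order $\log N$ is unavoidable.

To describe the construction, take $N=2^n$ and index rows and columns by $\bits^n$.
We will find a set of labels $v$, a sign matrix $W^v$ for each label, and a \textit{selector} $\Sel(x,y)$ that assigns a label to each entry, with three properties:
\begin{itemize}
\item[(i)]
each label consists of only $(\log n)^{O(1)}$ bits,
\item[(ii)]
for all $I$ and $J$ of size $K$, there is a label $v$ such that the restriction of $W^v$ to some dense submatrix $I_0\times J_0$ of $I\times J$ has spectral norm at most $\sqrt K$, and
\item[(iii)]
for all large $I_0$ and $J_0$ and for \textit{every} label $v$, there is a dense submatrix $I'\times J'$ of $I_0\times J_0$ on most of which $\Sel(x,y)=v$.
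\end{itemize}
Here, ``dense'' means that we keep a $2^{-(\log n)^{O(1)}}$ fraction of the rows and of the columns.
Given these, we define $M_{xy}:=W^{\Sel(x,y)}_{xy}$.
By (ii) and (iii), every large submatrix of $M$ then correlates on a dense piece with a matrix of small spectral norm, and duality gives a lower bound on its trace norm.
This last step is the generalized discrepancy method; see~\cite{LS,Sherstov}.

Properties (i) and (ii) are routine: $W^v$ hashes rows and columns into a Walsh--Hadamard matrix of order about $K$, and $v$ specifies this order and the two hash functions.
Property~(iii) is more delicate.
The selector must be nearly constant on many large submatrices, and yet each of these must contain a dense submatrix on which it nearly always takes a different value.
To arrange this, we feed each prefix of $x$, together with $y$, to a two-source extractor.
We say that the prefix \textit{fires} if the output ends in sufficiently many zeros, and we read the label from the output of the longest prefix that fires.
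Once a prefix is fixed, its output depends only on $y$, so we can make it fire with a chosen label by discarding columns.
Meanwhile, longer prefixes that still vary with $x$ rarely fire.
The prefixes between these two regimes are handled by letting the required number of zeros depend on the position.
See Algorithm~\ref{alg.entry} for a summary.

Using a pseudorandom test to distinguish a fixed block from a varying one is the idea behind the challenge--response mechanism of Barak, Kindler, Shaltiel, Sudakov, and Wigderson~\cite{BKSSW}, developed further in~\cite{BRSW}.
Searching over dyadic blocks is in the spirit of Cohen's entropy trees~\cite{Cohen}, and steering a short output to a desired seed by passing to a subsource was used by Gabizon and Shaltiel~\cite{GS}.
Our contribution is a selector with property~(iii), together with its application to Problem~\ref{prob.main}.

\begin{algorithm}[t]
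\SetAlgoLined
\KwData{$n=2^r$ with $r\geq2$, row index $x\in\bits^n$, column index $y\in\bits^n$}
\KwResult{Entry $M_{xy}\in\{\pm1\}$}

\medskip

\textit{Parameters}\\
Take $d$ and the hash functions $\{H_m\}_{m\in[n]}$ from Proposition~\ref{prop.seeded}\\
Put $c:=r+2d$, $b:=c+r+5$, and $L:=c+b(r+1)$\\
Take the extractor $E$ with $L$ output bits from Proposition~\ref{prop.two source}\\
Put $\ell_j:=b(r+1-\nu(j))$ for $j\in[n]$, where $2^{\nu(j)}$ is the largest power of $2$ dividing $j$

\medskip

\textit{Selection step}\\
Find the largest $j\in[n]$ such that the last $\ell_j$ bits of $E(x_{\leq j},y)$ are zero\\
Let $v$ denote the first $c$ bits of $E(x_{\leq j},y)$, or put $v:=0^c$ if there is no such $j$

\medskip

\textit{Evaluation step}\\
Parse $v$ as $(m,s,s')\in[n]\times\bits^d\times\bits^d$\\
Output $(-1)^{\langle H_m(x,s),H_m(y,s')\rangle}$

\caption{One entry of the matrix in Theorem~\ref{thm.main}
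\label{alg.entry}}
\end{algorithm}

To get a sense of the result, fix $\delta\in(0,1)$ and consider submatrices of order $K=N^\delta$.
The Walsh--Hadamard matrix guarantees rank $N^{2\delta-1}$, which is vacuous for $\delta\leq\frac12$, and extractors guarantee a positive power of $K$.
Theorem~\ref{thm.main} gives $K^{1-o(1)}$, and the same matrix continues to give $K^{1-o(1)}$ as long as $\log K\gg(\log\log N)^{C}$.

\subsection{Outline}

Section~\ref{sec.selector} recalls the two-source extractor that we need and uses it to build the selector.
In Section~\ref{sec.hadamard}, we combine the selector with hashed Walsh--Hadamard matrices to prove Theorem~\ref{thm.main}.
Section~\ref{sec.consequences} derives consequences for communication complexity and for graphs, and it records what our method does not give.

\section{Extractors and the longest firing prefix}
\label{sec.selector}

We use the multi-bit version of the Chattopadhyay--Zuckerman extractor~\cite{CZ}, which is due to Li~\cite{Li16}.
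It states that there are constants $C_0,\alpha>0$ such that for every sufficiently large $n'$ and every $k$ with $(\log n')^{C_0}\leq k\leq n'$, there is a polynomial-time function on $\bits^{n'}\times\bits^{n'}$ with at least $k^\alpha$ output bits whose output is within total variation distance $(n')^{-\alpha}$ of uniform whenever the two inputs are independent and have min-entropy at least $k$.
By padding the inputs, we may trade running time for smaller error:

\begin{proposition}
\label{prop.two source}
There is an absolute constant $C_1\geq1$ for which the following holds.
Given integers $n\geq4$ and $L\geq1$, put
\[
T:=\big\lceil2^{(L+\log n)^{C_1}}\big\rceil.
\]
There is a function $E\colon\bits^n\times\bits^n\to\bits^L$, computable in time $(2^Ln)^{O(1)}$, such that for all $X,Y\subseteq\bits^n$ of size at least $T$ and every $w\in\bits^L$,
\[
\tfrac12\cdot2^{-L}
\leq\mathbb P\{E(x,y)=w\}
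\leq\tfrac32\cdot2^{-L},
\]
where $(x,y)$ is uniformly distributed over $X\times Y$.
\end{proposition}

\begin{proof}
Put $n':=(2^Ln)^{C'}$ and $k:=\lceil\max\{(\log n')^{C_0},L^{1/\alpha}\}\rceil$.
If the integer constant $C'$ is large enough, then Li's theorem applies and $(n')^{-\alpha}\leq2^{-L-1}$.
Pad both inputs with zeros to length $n'$, apply Li's extractor, and keep the first $L$ output bits.
Finally, $k\leq(L+\log n)^{C_1}$ for a suitable constant $C_1$.
\end{proof}

We only use this property through the following consequence.

\begin{lemma}
\label{lem.few exceptions}
Take $E$ and $T$ as in Proposition~\ref{prop.two source}.
Fix $Y\subseteq\bits^n$ of size at least $T$ and $\Omega\subseteq\bits^L$ of density $\omega:=|\Omega|/2^L$, and define
\[
q(x):=\frac{|\{y\in Y:E(x,y)\in\Omega\}|}{|Y|}.
\]
Then fewer than $T$ strings $x$ satisfy $q(x)>\frac32\omega$, and fewer than $T$ satisfy $q(x)<\frac12\omega$.
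\end{lemma}

\begin{proof}
Summing Proposition~\ref{prop.two source} over $w\in\Omega$ shows that the average of $q$ over any set of at least $T$ strings resides in $[\frac12\omega,\frac32\omega]$.
\end{proof}

We now define the selector.
Fix $n=2^r$ with $r\geq2$ and a label length $c\geq1$.
For $j\in[n]$, let $\nu(j)\in\{0,\ldots,r\}$ denote the exponent of the largest power of $2$ that divides $j$, and put
\[
b:=c+r+5,
\qquad
\ell_j:=b\big(r+1-\nu(j)\big),
\qquad
L:=c+b(r+1).
\]
Take $E$ and $T$ from Proposition~\ref{prop.two source} for these values of $n$ and $L$.
For a string $z$ of length at most $n$, we write $E(z,y)$ for the value of $E$ after $z$ is padded with zeros to length $n$.
Note that distinct strings of the same length remain distinct after padding.

Let $x_{\leq j}$ denote the first $j$ bits of $x$.
We say position $j\in[n]$ \textbf{fires} at $(x,y)$ if the last $\ell_j$ bits of $E(x_{\leq j},y)$ are zero, and its \textbf{label} is the first $c$ bits of $E(x_{\leq j},y)$.
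Since $\ell_j\leq L-c$, these two sets of bits are disjoint.
Define $\Sel(x,y)\in\bits^c$ to be the label of the largest position that fires at $(x,y)$, or $0^c$ if no position fires.

\begin{theorem}
\label{thm.selector}
Put $D:=2^bT$ and $R:=32n^2TD^r$.
For all $I,J\subseteq\bits^n$ of size at least $R$ and every $v\in\bits^c$, there exist $I'\subseteq I$ and $J'\subseteq J$ such that
\[
|I'|\geq\frac{|I|}{R},
\qquad
|J'|\geq\frac{|J|}{R},
\]
and $\Sel(x,y)=v$ for at least $\frac78$ of the pairs $(x,y)\in I'\times J'$.
Furthermore, $\log R=(c+r)^{O(1)}$, and $\Sel$ can be evaluated in time $2^{O(r(c+r))}$.
\end{theorem}

\begin{proof}
The last sentence follows from $L=O(r(c+r))$ and $\log T=(L+r)^{O(1)}$.
For the main claim, first observe that $T\geq2^L$, and so
\begin{equation}
\label{eq.R large}
R\geq2^{L+1}T.
\end{equation}
Given a set $X\subseteq\bits^n$ and a string $z$, let $X[z]$ denote the members of $X$ that begin with $z$.

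We start by discarding rows on which the extractor misbehaves.
Call a string $z$ of length $j\in[n]$ \textit{exceptional} if either of the following holds:
\begin{itemize}
\item
for more than a $\frac32\cdot2^{-\ell_j}$ fraction of $y\in J$, the last $\ell_j$ bits of $E(z,y)$ are zero, or
\item
for less than a $\frac12\cdot2^{-\ell_j-c}$ fraction of $y\in J$, the last $\ell_j$ bits of $E(z,y)$ are zero and the first $c$ bits equal $v$.
\end{itemize}
By Lemma~\ref{lem.few exceptions}, there are fewer than $2T$ exceptional strings of each length, and hence fewer than $2nT$ in total.
Call $z$ \textit{light} if $|I[z]|\leq|I|/(4nT)$, and \textit{heavy} otherwise.
Let $I_1$ consist of those $x\in I$ that have no prefix that is both light and exceptional.
Then
\[
|I_1|
\geq|I|-2nT\cdot\frac{|I|}{4nT}
=\frac{|I|}{2}.
\]

The empty string is heavy, while every string of length $n$ is light since $|I|\geq4nT$.
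Thus, every $x\in I_1$ has a shortest light prefix, and this prefix is a one-bit extension of a heavy string of length less than $n$.
There are fewer than $4nT$ heavy strings of each length, which leaves at most $8n^2T$ possibilities.
It follows that some nonempty light string $p_0$ satisfies
\begin{equation}
\label{eq.first prefix}
|I_1[p_0]|
\geq\frac{|I|}{16n^2T}.
\end{equation}
Every extension of a light string is light.
By the definition of $I_1$, we therefore have
\begin{equation}
\label{eq.no exceptions}
x_{\leq j}\text{ is not exceptional whenever }x\in I_1[p_0]\text{ and }|p_0|\leq j\leq n.
\end{equation}

Next, we extend $p_0$ to a prefix after which the rows branch.
For $1\leq i<n$, put $i^+:=i+2^{\nu(i)}$.
Since $i$ is an odd multiple of $2^{\nu(i)}$ and $n$ is a power of $2$, we have
\begin{equation}
\label{eq.dyadic}
i^+\leq n,
\qquad
\nu(i^+)>\nu(i),
\qquad
\nu(j)<\nu(i)\quad\text{whenever }i<j<i^+.
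\end{equation}
Initialize $p:=p_0$, and repeat the following for as long as possible: if $|p|<n$ and some extension $p'$ of $p$ of length $|p|^+$ satisfies $|I_1[p']|>|I_1[p]|/D$, then replace $p$ with $p'$.
Each replacement increases $\nu(|p|)$, and so there are at most $r$ of them.
Let $p$ denote the final string, let $i$ denote its length, and put $I':=I_1[p]$.
By~\eqref{eq.first prefix},
\[
|I'|
\geq\frac{|I|}{16n^2TD^r}
=\frac{2|I|}{R}
\geq2.
\]
In particular, $i<n$.
Since no further replacement is possible, it follows that
\begin{equation}
\label{eq.branching}
|I'[z]|\leq\frac{|I'|}{D}
\qquad
\text{for every string }z\text{ of length at least }i^+.
\end{equation}

Now let $J'$ consist of those $y\in J$ for which the last $\ell_i$ bits of $E(p,y)$ are zero and the first $c$ bits equal $v$.
By~\eqref{eq.no exceptions}, $p$ is not exceptional, and so
\begin{equation}
\label{eq.columns}
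|J'|
\geq2^{-\ell_i-c-1}|J|
\geq2^{-L-1}|J|.
\end{equation}
Together with~\eqref{eq.R large}, this gives both $|J'|\geq|J|/R$ and $|J'|\geq T$.
At every $(x,y)\in I'\times J'$, position $i$ fires with label $v$.
Hence, $\Sel(x,y)=v$ unless some position $j>i$ also fires.
We claim that each such $j$ fires on at most a $3\cdot2^{c-b}$ fraction of $I'\times J'$, and we proceed in cases.

First, suppose $i<j<i^+$.
Then~\eqref{eq.dyadic} gives $\ell_j\geq\ell_i+b$.
For each $x\in I'$, the prefix $x_{\leq j}$ is not exceptional by~\eqref{eq.no exceptions}.
Thus, the number of $y\in J$ for which $j$ fires at $(x,y)$ is at most
\[
\tfrac32\cdot2^{-\ell_j}|J|
\leq3\cdot2^{\ell_i+c-\ell_j}|J'|
\leq3\cdot2^{c-b}|J'|,
\]
where the first step applies~\eqref{eq.columns}.

Next, suppose $j\geq i^+$.
Since $|J'|\geq T$, we may apply Lemma~\ref{lem.few exceptions} with $Y=J'$.
It shows that fewer than $T$ strings $z$ of length $j$ make position $j$ fire for more than a $\frac32\cdot2^{-\ell_j}$ fraction of $y\in J'$.
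By~\eqref{eq.branching}, the rows that begin with one of these strings make up at most a $T/D=2^{-b}$ fraction of $I'$.
Since $\ell_j\geq b$, the fraction of $I'\times J'$ on which $j$ fires is at most
\[
2^{-b}+\tfrac32\cdot2^{-\ell_j}
\leq3\cdot2^{c-b}.
\]

This proves the claim.
Summing over $j$, the fraction of $I'\times J'$ on which $\Sel\neq v$ is at most $3n\cdot2^{c-b}=\frac{3}{32}<\frac18$.
\end{proof}

\section{Nearly full rank from Walsh--Hadamard matrices}
\label{sec.hadamard}

It remains to supply the matrices $W^v$.
For this, we need a small family of hash functions, one of which nearly preserves the size of any given set.
Raz, Reingold, and Vadhan~\cite{RRV} construct polynomial-time seeded extractors that, for any constant error, extract all $m$ bits from an $n$-bit source of min-entropy $m$ using a seed of length $O(\log^3n)$.
A distribution within total variation distance $\frac12$ of uniform is supported on at least half of its range, and so their result implies the following.

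\begin{proposition}
\label{prop.seeded}
For every $n\geq4$, there are an integer $d=O(\log^3n)$ and polynomial-time functions $H_m\colon\bits^n\times\bits^d\to\bits^m$ for $m\in[n]$ such that every $X\subseteq\bits^n$ of size at least $2^m$ satisfies
\[
\big|H_m\big(X\times\bits^d\big)\big|\geq2^{m-1}.
\]
\end{proposition}

Take $n=2^r$ and $c:=r+2d$, and identify the set of labels $\bits^c$ with $[n]\times\bits^d\times\bits^d$.
For each label $v=(m,s,s')$, define
\[
W^v_{xy}:=(-1)^{\langle H_m(x,s),H_m(y,s')\rangle},
\qquad
x,y\in\bits^n,
\]
where the inner product is taken over $\mathbb F_2$.

\begin{lemma}
\label{lem.some label}
For all $I,J\subseteq\bits^n$ of size $K\geq2$, there exist a label $v$ and subsets $I_0\subseteq I$ and $J_0\subseteq J$, each of size at least $K/2^{d+2}$, such that
\[
\|W^v_{I_0\times J_0}\|_{2\to2}\leq\sqrt K.
\]
\end{lemma}

\begin{proof}
Put $m:=\lfloor\log K\rfloor\in[n]$.
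By Proposition~\ref{prop.seeded} and the pigeonhole principle, there is a seed $s$ for which $H_m(\cdot,s)$ takes at least $2^{m-1-d}\geq K/2^{d+2}$ values on $I$.
Form $I_0$ by selecting one preimage of each value.
Select $s'$ and $J_0$ in the same way, and put $v:=(m,s,s')$.
Then, up to the order of its rows and columns, $W^v_{I_0\times J_0}$ is a submatrix of the Walsh--Hadamard matrix of order $2^m$, which has spectral norm $2^{m/2}\leq\sqrt K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $n=2^r$ denote the smallest power of $2$ that is at least $\log N$.
Then $2\leq r<\log\log N+1$.
Identify $[N]$ with a subset of $\bits^n$, take the selector from Section~\ref{sec.selector} with $c=r+2d=O(r^3)$, and define
\[
M_{xy}:=W^{\Sel(x,y)}_{xy}.
\]
By Theorem~\ref{thm.selector} and Proposition~\ref{prop.seeded}, each entry can be computed in time $2^{O(r^4)}=N^{o(1)}$.

Put $K_0:=2^{d+2}R$, with $R$ as in Theorem~\ref{thm.selector}.
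Then $\log K_0=r^{O(1)}$.
Since $\log\log N\geq2$, we may select the absolute constant $C$ so that $Q\geq6K_0^2$.
Now fix $I$, $J$, and $B$ as in the theorem statement.
If $K<K_0$, then
\[
\|B\|_*
\geq\|B\|_F
\geq\frac{K}{3}
\geq\frac{K^{3/2}}{3\sqrt{K_0}}
\geq\frac{K^{3/2}}{Q}.
\]

Suppose instead that $K\geq K_0$, and take $v$, $I_0$, and $J_0$ from Lemma~\ref{lem.some label}.
Then $|I_0|,|J_0|\geq R$, and so Theorem~\ref{thm.selector} delivers $I'\subseteq I_0$ and $J'\subseteq J_0$, each of size at least $K/K_0$, such that $M$ agrees with $W^v$ on at least $\frac78$ of $I'\times J'$.
Let $Z\in\mathbb R^{I\times J}$ equal $W^v$ on $I'\times J'$ and zero elsewhere.
The nonzero part of $Z$ is a submatrix of $W^v_{I_0\times J_0}$, and so $\|Z\|_{2\to2}\leq\sqrt K$.
On $I'\times J'$, we have $B_{xy}Z_{xy}\geq\frac13$ wherever $M$ and $W^v$ agree, and $B_{xy}Z_{xy}\geq-1$ everywhere.
Thus,
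\[
\sqrt K\cdot\|B\|_*
\geq\sum_{x\in I}\sum_{y\in J}B_{xy}Z_{xy}
\geq\Big(\frac78\cdot\frac13-\frac18\Big)|I'||J'|
=\frac{|I'||J'|}{6}
\geq\frac{K^2}{6K_0^2},
\]
where the first step is the duality between the trace and spectral norms.
Hence, $\|B\|_*\geq K^{3/2}/Q$ in both cases, and the bound on $\rank B$ follows from~\eqref{eq.trace vs rank}.
\end{proof}

\section{Consequences and limitations}
\label{sec.consequences}

Throughout this section, $M$ and $Q$ are as in Theorem~\ref{thm.main}.
Any $K\times K$ sign matrix can be computed with $\log K+O(1)$ bits of communication, since one party may simply send its input.
With shared entanglement, superdense coding~\cite{BW} reduces this to $\frac12\log K+O(1)$ qubits.
On no submatrix of $M$ can one do much better.

\begin{corollary}
\label{cor.communication}
Let $I,J\subseteq[N]$ have size $K$, and consider protocols that compute $M_{xy}$ with error probability at most $\frac13$ for every $(x,y)\in I\times J$.
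\begin{itemize}
\item[(a)]
Every public-coin protocol communicates at least $\log K-2\log Q$ bits.
\item[(b)]
Every quantum protocol, even with shared entanglement, communicates at least $\frac12\log K-\log Q-O(1)$ qubits.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), suppose the protocol communicates $t$ bits.
For each setting of the coins, its outputs form a sign matrix that is constant on each of at most $2^t$ rectangles.
This matrix has rank at most $2^t$, and so its trace norm is at most $2^{t/2}K$ by~\eqref{eq.trace vs rank}.
The average $B$ of these matrices satisfies the hypothesis of Theorem~\ref{thm.main}.
By the triangle inequality, $K^{3/2}/Q\leq\|B\|_*\leq2^{t/2}K$.

For (b), let $\gamma_2$ denote the factorization norm.
Linial and Shraibman~\cite{LS} show that a $t$-qubit protocol of this kind yields a matrix $A$ with $1\leq M_{xy}A_{xy}\leq3$ on $I\times J$ and $\log\gamma_2(A)\leq t+O(1)$.
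Every $K\times K$ matrix satisfies $\gamma_2(A)\geq\|A\|_*/K$, and so it suffices to apply Theorem~\ref{thm.main} to $B=A/3$.
\end{proof}

Since every submatrix is hard, we also obtain a nearly optimal bound in a model where the parties are told, at no cost, which rectangle of a list is the first to contain their input.
The proof is the usual deletion argument for decision lists; cf.~\cite{IW}.

\begin{corollary}
\label{cor.lists}
Let $P_1,\ldots,P_u$ be rectangles that cover $[N]\times[N]$, and suppose that for each $a\in[u]$, some $t_a$-bit public-coin protocol computes $M$ with error probability at most $\frac13$ on $P_a\setminus(P_1\cup\cdots\cup P_{a-1})$.
Then
\[
\sum_{a\in[u]}2^{t_a}\geq\frac{N}{Q^2}.
\]
\end{corollary}

\begin{proof}
Start with $I=J=[N]$.
Before step $a$, the rectangle $I\times J$ is disjoint from $P_1,\ldots,P_{a-1}$.
Write $P_a\cap(I\times J)=X\times Y$.
The $a$th protocol computes $M$ on $X\times Y$, and so Corollary~\ref{cor.communication}(a) gives $\min\{|X|,|Y|\}\leq Q^22^{t_a}$.
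Delete the smaller of $X$ and $Y$ from $I$ or $J$, respectively.
After step $u$, the rectangle $I\times J$ is empty, and so we deleted at least $N$ rows and columns in total.
\end{proof}

For comparison, listing the rows of any sign matrix achieves $\sum_a2^{t_a}=2N$.

Next, recall that the \textbf{energy} of a graph is the trace norm of its adjacency matrix.
For a graph on $k$ vertices, it is at most $k(1+\sqrt k)/2$~\cite{KM}.

\begin{corollary}
\label{cor.graphs}
There is an $N$-vertex graph, constructible in time $N^{2+o(1)}$, in which every induced subgraph on at least $2K$ vertices has adjacency rank at least $K/Q^2-1$ and energy at least $(K^{3/2}/Q-K)/2$.
\end{corollary}

\begin{proof}
For $x<y$, join $x$ and $y$ precisely when $M_{xy}=-1$.
Given a set of at least $2K$ vertices, let $I$ and $J$ denote its $K$ smallest and $K$ largest members.
Then the adjacency matrix of the induced subgraph has $(\mathbf 1\mathbf 1^\top-M_{I\times J})/2$ as a submatrix.
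Neither rank nor trace norm increases when passing to a submatrix, and $\mathbf 1\mathbf 1^\top$ has rank $1$ and trace norm $K$.
The result now follows from Theorem~\ref{thm.main}.
\end{proof}

We close by stating what we have not shown.
First, our bounds are worst-case bounds on each submatrix.
They do not control the average entry of a submatrix, and so $M$ is not shown to be a two-source extractor.
Second, the selector takes the desired value on only most of $I'\times J'$.
Our proof tolerates these errors because it is spectral, but it says nothing about rank over $\mathbb F_2$ or about sign-rank.
Third, while $M$ can be written down in nearly quadratic time, our bound on the time to compute a single entry is quasi-polynomial in $\log N$ rather than polynomial.
Finally, it remains open whether the factor $Q$ can be reduced to a power of $\log N$.

\end{document}
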